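# Nonuniqueness for the normalized $p$-Poisson and $\infty$-Poisson equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dirichlet problem for $-\Delta_p^Nu=f$ has a unique viscosity solution when $f>0$. We show that a single zero of $f$ can destroy uniqueness. This happens for every $2<p\le\infty$ when $n\ge3$, for every $1<p<2$ when $n\ge4$, and for the non-normalized $\infty$-Laplacian when $n\ge3$. We also show that, for $n\ge2$ and $p<\infty$, the equation $-|Du|^\gamma\Delta_p^Nu=f$ has uniqueness for all smooth $f$ if and only if $\gamma=p-2$.

## 1. Introduction

Let $\Delta_\infty^Nu=|Du|^{-2}\langle D^2u\,Du,Du\rangle$, and let $\Delta_p^N=\Delta+(p-2)\Delta_\infty^N$ for $1<p<\infty$. For $\gamma>-1$ we study viscosity solutions $u\in C(\overline\Omega)$ of
$$F[u]:=-|Du|^\gamma\Delta_p^Nu=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{D}$$
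Throughout, $\Omega\subset\mathbb R^n$ is a bounded domain that contains $0$ and satisfies a uniform exterior ball condition. The case $\gamma=0$ describes tug-of-war with running payoff $f$ [PSSW, PS]. The case $p=\infty$, $\gamma=2$ is the equation $-\Delta_\infty u=f$.

**Previous results.** Uniqueness holds in the variational case $\gamma=p-2$, where viscosity solutions are weak solutions [JLM, JJ]. It also holds when $f\equiv0$, $f>0$ or $f<0$ [J, JLM, BD, PSSW, LW, KMP, AS].

For $p=\infty$ there are counterexamples with sign-changing $f$ [PSSW, LW]. For $p=\infty$ and $\gamma=0$, Armstrong and Smart [AS] proved uniqueness for generic $f$. They also proved that their discrete version of the problem has a unique solution for every $f\ge0$.

Uniqueness has remained open in three cases, which together form the first open problem in [P, §7]:

- $p<\infty$ and $f$ changes sign;
- $p<\infty$ and $f\ge0$;
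- $p=\infty$ and $f\ge0$.

Lindqvist [L, §10] records the last question for $\Delta_\infty$. Miao, Peng and Zhou [MPZ] built a Calderón–Zygmund $L^2$-theory of existence and regularity for (D), and note that uniqueness is open (Remarks 1.4(ii) and 6.2). We answer all these questions in the negative.

**Theorem 1.** *Assume one of the following:*

- *(a) $p=\infty$, $\gamma\ge0$, $n\ge3$;*
- *(b) $2<p<\infty$, $\gamma=0$, $n\ge3$;*
- *(c) $1<p<2$, $\gamma=0$, $n\ge4$.*

*For every $m\in\mathbb N$ there is $f\in C^m(\mathbb R^n)$, smooth and strictly positive on $\mathbb R^n\setminus\{0\}$, for which (D) has a continuum of solutions.*

**Theorem 2.** *Let $n\ge2$, $1<p<\infty$, $\gamma>-1$ and $\gamma\ne p-2$. There is $f\in C_c^\infty(\Omega)$ for which (D) has a continuum of solutions, one of them in $C_c^\infty(\Omega)$. Hence (D) is uniquely solvable for all smooth $f$ if and only if $\gamma=p-2$.*

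Second-order regularity does not restore uniqueness. For example, if $\Omega$ is convex, $\gamma=0$ and $p<3+\frac2{n-2}$, then all these solutions lie in $W^{2,2}(\Omega)$ by [MPZ, Theorem 1.5]. For $f\ge0$ and $\gamma=0$, we do not settle the case $n=2$, or the case $n=3$ with $p<2$.

**Method.** We construct sources that have a definite effect on one function and an arbitrarily small effect on another. We then let copies of them accumulate at the origin.

For Theorem 2 a radial bump suffices (§3). Nonnegative sources need more geometry. For $p=\infty$ we use thin tubes, whose effect depends on the direction of the gradient (§5). For $p<\infty$ we use a snowflake (§§6–7). The idea of iterating a small bump to exploit a cubic term is due to Wolff [W], and was adapted to $p$-harmonic measure in [LNV]. We prove the version we need.

## 2. Preliminaries

Viscosity solutions are understood as in [CIL] for $\gamma\ge0$, with semicontinuous envelopes, and as in [BD] or [AR, §2] for $\gamma<0$. A *strict subsolution* is one that locally satisfies $F\le-c$ for some $c>0$. We use the identities
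$$F[a\,u(\cdot/\rho)]=a^{1+\gamma}\rho^{-2-\gamma}F[u](\cdot/\rho),\qquad \Delta_p^Ng(u)=g'\Delta_p^Nu+c_p\,g''|Du|^2, \tag{2.1}$$
where $a>0$, $g'>0$, $c_p=p-1$ and $c_\infty=1$.

The following two rules, and their analogues for supersolutions, are immediate from the definitions.

- **Flat points.** If $f(x_0)\ge0$ and $u(x)=u(x_0)+o(|x-x_0|^2)$, then the subsolution condition holds at $x_0$.
- **Gluing.** Let $u_0$ be continuous. Let $U_i\in C(\overline B_i)$ be subsolutions on a locally finite family of balls, with $U_i<u_0$ on $\partial B_i$. Then $u=\max\{u_0,\max_iU_i\}$ is continuous. It is a subsolution if $u_0$ satisfies the subsolution condition wherever $u=u_0$.

**Lemma 2.1.** *Let $f,u,v\in C(\overline\Omega)$ satisfy $F[u]\le f\le F[v]$ in $\Omega$ and $u\le0\le v$ on $\partial\Omega$. If $d:=\max(u-v)>0$, then (D) has a continuum of solutions.*

*Proof.* For each exterior tangent ball $B(z,r_0)$ put $\psi_z=K(r_0^{-q}-|x-z|^{-q})$. Choose $q$ and then $K$ so large that $F[\psi_z]>\|f\|_\infty$ in $\Omega$. Then $\psi=\min_z\psi_z$ is a supersolution, $-\psi$ is a subsolution, and $\psi=0$ on $\partial\Omega$. Using $\pm\psi_z$ as test functions gives $u\le\psi$ and $v\ge-\psi$.

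For $0\le c\le d$ we therefore have an ordered pair
$$\underline u=\max\{u-c,-\psi\}\ \le\ \overline u=\min\{v+d-c,\psi\}$$
consisting of a subsolution and a supersolution. Both vanish on $\partial\Omega$. At a maximum point $x_0$ of $u-v$, both equal $u(x_0)-c$.

The equation $F[w]+\varepsilon(w-\underline u)=f$ is strictly proper, so the comparison principle and Perron's method apply to it ([CIL]; see [OS, BD] for singular operators). They give a solution with $\underline u\le w_\varepsilon\le\overline u$.

The functions $w_\varepsilon$ are locally equicontinuous. This follows from [AR, Theorem 1.1] if $p<\infty$, and from comparison with $K|x-y|^{1/2}$ if $p=\infty$. By stability, a subsequential limit as $\varepsilon\to0$ solves (D). Its value at $x_0$ is $u(x_0)-c$. ∎

## 3. Proof of Theorem 2

**A compactly supported solution.** Let $V$ be radial, with $V=0$ for $r\ge\frac14$. Let $V'=\exp\big(-1/((r-\frac18)(\frac14-r))\big)$ on $(\frac18,\frac14)$ and $V'=0$ elsewhere. Then $g=|V'|^\gamma V'$ is smooth, and
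$$F[V]=\phi:=-\frac{p-1}{1+\gamma}g'-\frac{n-1}rg .$$
This holds in the viscosity sense, because $D^2V=0$ and $\phi=0$ wherever $DV=0$. Integration by parts gives
$$\int\phi\,dx=|S^{n-1}|(n-1)\frac{p-2-\gamma}{1+\gamma}\int_0^\infty g\,r^{n-2}dr\ne0.$$
Multiply $V$ by a real constant so that $\int\phi=1$.

**The source.** By scaling we may assume $\overline B_3\subset\Omega$. We choose small numbers $\varepsilon,\sigma,\kappa$, in that order. Put
$$u_0=-e^{-1/|x|},\qquad \lambda=|Du_0|,\qquad \rho=\kappa|x|^2.$$
Take the maximal dyadic cubes $Q$ of side $\ell_Q\le\varepsilon\inf_Q\rho$, and keep those that meet $B_2$. They have disjoint interiors and cover $B_2\setminus\{0\}$. Their centers $x_Q$ satisfy $\ell_Q\ge\varepsilon\rho(x_Q)/4$. Define
$$v=\sum_Qa_QV\Big(\frac{x-x_Q}{\ell_Q}\Big),\qquad f=\sum_Qb_Q\,\phi\Big(\frac{x-x_Q}{\ell_Q}\Big),$$
where
$$b_Q=\frac{\sigma\lambda(x_Q)^{1+\gamma}}{\rho(x_Q)}=a_Q^{1+\gamma}\ell_Q^{-2-\gamma}.$$
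The amplitudes decay faster than any power of $|x_Q|$. Hence $v,f\in C_c^\infty(B_3)$, both vanish to infinite order at $0$, and $v$ solves (D). For small $\kappa$ we have $|v|<\frac1{12}$.

**A larger subsolution.** Fix $0<|x_0|\le1$, and evaluate $\lambda$, $\rho$ and $e=Du_0/\lambda$ at $x_0$. Put $y=(x-x_0)/\rho$ and $\tilde f(y)=\rho f(x)/(\sigma\lambda^{1+\gamma})$.

On $\{|y|\le1\}$, the function $\tilde f$ is a sum of rescaled copies of $\phi$ with amplitudes in $[\frac12,2]$. There is one copy on each cube of a tiling with sides in $[\varepsilon/8,2\varepsilon]$. Solve
$$-\Delta\chi-(p-2)\chi_{ee}=\tilde f-\tfrac14\ \text{ in }B_1,\qquad\chi=0\ \text{ on }\partial B_1.$$
As $\varepsilon\to0$, every weak-$*$ limit of such functions $\tilde f$ is at least $\frac12$. The functions $\chi$ are precompact in $C(\overline B_1)$ by $W^{2,q}$ estimates. So we can fix $\varepsilon$ and $c>0$ such that $\chi(0)\ge2c$, uniformly in $x_0$ and $\kappa$.

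With $\varepsilon$ fixed, Schauder estimates bound $\|\chi\|_{C^2}$ uniformly. Therefore, for small $\sigma$,
$$F[e\cdot y+\sigma\chi]=\sigma(\tilde f-\tfrac14)+O(\sigma^2)\le\sigma\tilde f.$$
It follows that
$$U_{x_0}=u_0(x_0)+\lambda\rho\big(e\cdot y+\sigma(\chi-c)\big)$$
satisfies $F[U_{x_0}]\le f$ in $B(x_0,\rho)$. In this ball $u_0=u_0(x_0)+\lambda\rho(e\cdot y+O(\kappa))$. For small $\kappa$, we get $U_{x_0}<u_0$ on the boundary of the ball and $U_{x_0}>u_0$ near $x_0$.

Choose a family of points $x_0$, locally finite away from $0$, such that the sets $\{U_{x_0}>u_0\}$ cover $\overline B_1\setminus\{0\}$. Gluing gives a subsolution $u$ in $B_1\setminus\{0\}$. Since $\lambda\rho=\kappa|u_0|$, we have $u_0\le u\le u_0/2$. Thus $0$ is a flat point, $u(0)=0$, and $u<-\frac16$ on $\partial B_1$.

The function $\max\{u+\frac1{12},v\}$, extended by $v$ outside $B_1$, is a subsolution. It vanishes on $\partial\Omega$ and exceeds $v$ at $0$. Lemma 2.1 completes the proof. ∎

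## 4. Reduction of Theorem 1 to a building block

**Proposition 4.1.** *Assume (a), (b) or (c). There are constants $\eta>0$, $a\ge0$, $R>a+10$, $C$ and $C_m$ ($m\in\mathbb N$) with the following property. For every $M\ge1$ there are $0\le f\in C_c^\infty(B_1)$, $U\in C(\overline B_R)$ and $V\in C(\overline B_2)$ such that:*

1. *$F[U]\le f$ and $U\le C$ in $B_R$, $\ U\le x_n$ on $\partial B_R$, and $U\ge x_n+2\eta$ on $\overline B(-ae_n,10)$;*
2. *$|V|\le1$, and $F[V]\ge Mf+c$ in $B_2$ for some $c=c(M)>0$;*
3. *$\|f\|_{C^m}\le C_mM^{C_m}$ for every $m$.*

This is proved in §§5–7. It is enough to obtain $|V|\le C$, and to treat a sequence $M\to\infty$ with bounded consecutive ratios.

We now deduce Theorem 1. Fix $m$ and put $\varepsilon=1/(2+4C_m)$.

### Step 1. Two homogeneous functions

There are $k>2m+6$, a spherical cap $S$, and a positive $p$-harmonic function $H=r^k\phi(\omega)$ in the cone over $S$, with the following properties. The profile $\phi$ lies in $C^1(\overline S)$ and is smooth up to $\partial S$ in a collar of $\partial S$. On $\partial S$ we have $\phi=0$ and $\nabla\phi\ne0$.

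For $p=\infty$, $H$ is Aronsson's solution rotated about its axis, which exists for every $k>1$ [A, BGV].

For $p<\infty$, such a solution exists for every cap, with some $k>0$ [T, PV]. Hopf's lemma and Schauder theory give the stated boundary regularity. Extended by zero, $H$ is $p$-subharmonic, so the local maximum estimate gives $\sup_{B_1}H\le C|S|^{1/p}2^k\sup_{B_1}H$. Hence $k\to\infty$ as the cap shrinks.

Extend $\phi$ by zero and regard it as $0$-homogeneous. Put $k_\pm=(1\pm\varepsilon)k$. Let $0\le\zeta\le1$ be smooth on $\overline S$, supported in the collar, and equal to $1$ near $\partial S$. For small $b>0$ define
$$W_0=r^{k_+}\big(\phi^{1+\varepsilon}-b^{1+\varepsilon}\zeta\big)^+,$$
extended by zero outside the cone. Then $\{W_0>0\}=\{\phi>b\}$.

We claim that $W_0$ is a strict subsolution on this set. Outside the support of $\zeta$ this follows from (2.1). In the collar, at $r=1$, we have
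$$|DH^{1+\varepsilon}|\ge c\phi^\varepsilon,\qquad |D^2H^{1+\varepsilon}|\le C\phi^{\varepsilon-1},\qquad\Delta_p^NH^{1+\varepsilon}\ge c\phi^{\varepsilon-1}.$$
Where $\phi>b$, the perturbation changes the direction of the gradient by $O(b)$. So it changes $\Delta_p^N$ by $O(b\phi^{\varepsilon-1})$, which proves the claim.

Next let $\Theta>0$ be smooth and constant near $0$, with $\Theta(t)=t$ for $t\ge b/3$. Put
$$u_0=-r^{k_-}\Theta(\phi)^{1-\varepsilon}.$$
Away from $0$, this function is negative and $C^1$, and $Du_0\neq0$. By (2.1), $F[u_0]\le0$ in $\{\phi>b/3\}$.

### Step 2. Perforation

Let $\kappa>0$ be small. Choose a set $\{x_i\}\subset\{x\ne0:\phi\le b/2\}$ that is maximal subject to two conditions:

- it is invariant under $x\mapsto2^{\pm1}x$;
- the balls $\overline B(x_i,2\rho_i)$, where $\rho_i=\kappa|x_i|$, are disjoint.

Write $B_i=B(x_i,\rho_i)$. Every nonzero point of $\{\phi\le b/2\}$ lies in some $5B_i$, and $W_0=0$ on every $2B_i$.

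*Claim.* There is a continuous $W\ge0$ with $W(2x)=2^{k_+}W(x)$ that is a strict subsolution on $\{W>0\}$, vanishes on every $\overline B_i$, and is positive outside $\{0\}\cup\bigcup2B_i$.

To prove it, note that $D=\mathbb R^n\setminus(\{0\}\cup\bigcup\overline B_i)$ is open and connected. Call a continuous $W'\ge W_0$ *admissible* if it equals $W_0$ outside a compact subset of $D$ and is a strict subsolution where it is positive.

Suppose that $W'$ is admissible, $W'(z)>0$ and $\overline B(z,r)\subset D$. Then
$$\max\big\{W',\ \mu(e^{-q|x-z|^2}-e^{-qr^2})\big\}$$
is positive on $B(z,r)$. It is admissible if we take $q$ large and then $\mu$ small. Indeed, the second entry is then a strict subsolution outside a small ball about $z$, and lies below $W'$ on that ball.

By connectedness and compactness, some admissible $W'$ is positive on $\{1\le|x|\le2\}\setminus\bigcup2B_i$. Put $W(x)=\sup_{j\in\mathbb Z}2^{-jk_+}W'(2^jx)$. Away from $0$ this is locally a finite maximum, and the claim follows.

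Multiply $W$ by a constant so that $W>3|x_i|^{k_+}$ on $\partial(2B_i)$ for all $i$.

### Step 3. The source

Let $\lambda_i=|Du_0(x_i)|$, and let $O_i$ be a rotation with $O_ie_n=Du_0(x_i)/\lambda_i$. Put $z^i=O_i^{-1}(x-x_i)/\rho_i$. For a small $\alpha>0$, let $(f_i,U_i,V_i)$ be the block of Proposition 4.1 with
$$M_i=\max\Big\{1,\Big(\frac{\lambda_i\rho_i}{\alpha|x_i|^{k_+}}\Big)^{1+\gamma}\Big\}.$$
Define
$$f_*=\sum_i\lambda_i^{1+\gamma}\rho_i^{-1}f_i(z^i)\ge0.$$
For $|x_i|\le1$ we have $M_i\le C|x_i|^{-2\varepsilon k(1+\gamma)}$. Hence $\|f_*\|_{C^m(B_i)}\le C|x_i|^E$, where
$$E=(1+\gamma)\big((1-\varepsilon-2\varepsilon C_m)k-1\big)-1-m\ \ge\ \tfrac k2-2-m>0.$$
So $f_*\in C^m(\mathbb R^n)$ and $f_*(0)=0$.

### Step 4. The subsolution

The function
$$\hat U_i=u_0(x_i)+\lambda_i\rho_i\big(U_i(z^i)-\eta\big)$$
satisfies $F[\hat U_i]\le f_*$ in $RB_i$. If $\kappa$ is small, independently of $\alpha$, then
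$$|u_0-u_0(x_i)-\lambda_i\rho_iz^i_n|<\eta\lambda_i\rho_i\quad\text{on }\overline{RB_i}.$$
Thus $\hat U_i<u_0$ on $\partial(RB_i)$, and $\hat U_i>u_0$ on $\{|z^i+ae_n|\le10\}$.

These last sets cover $\{x\ne0:\phi\le b/3\}$. Indeed, for such an $x$, the point $x+a\kappa|x|Du_0(x)/|Du_0(x)|$ lies in $\{\phi\le b/2\}$, hence in some $5B_i$. Then $|z^i(x)+ae_n|\le5+o(1)$ as $\kappa\to0$.

By gluing, $u=\max\{u_0,\max_i\hat U_i\}$ satisfies $F[u]\le f_*$ away from $0$. Since $U_i\le C$ and $\lambda_i\rho_i\le C\kappa|u_0(x_i)|$, we have $u_0\le u\le u_0/2$. So $u(0)=0$, and $0$ is a flat point.

### Step 5. The supersolution

Put $v=-\alpha W$ outside $\bigcup 2B_i$, and
$$v=\alpha\min\big\{-W,\ |x_i|^{k_+}(V_i(z^i)-2)\big\}\quad\text{in }2B_i.$$
The first entry is the smaller one near $\partial(2B_i)$, and the second is the smaller one near $\overline B_i$.

At a nonzero point where $v=-\alpha W$, we have $W>0$ and $f_*=0$ nearby. For the second entry we use (2.1) and the choice of $M_i$. Together these give $F[v]\ge f_*+c$ locally in $\mathbb R^n\setminus\{0\}$, with local constants $c>0$.

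By a partition of unity, we can therefore add to $f_*$ a smooth function, positive off $0$ and vanishing at $0$, so that the sum $f$ still satisfies $F[v]\ge f$ off $0$. Also $|v|\le C\alpha|x|^{k_+}$ with $C$ independent of $\alpha$. So $v(0)=0$, and $0$ is a flat point.

We now have $F[u]\le f\le F[v]$ in $\mathbb R^n$. Let $c_*=\min_{\partial\Omega}|u_0|/2$, and fix $\alpha$ so that $v\ge-c_*/2$ on $\partial\Omega$. Lemma 2.1, applied to $u+c_*$ and $v+c_*/2$, proves Theorem 1. ∎

## 5. The block for $p=\infty$

Use polar coordinates $x=4e_n+r\omega$, and put
$$\varrho=\sqrt{x_1^2+(4-x_n)^2},\qquad s=\arctan\frac{x_1}{4-x_n},\qquad y_j=\frac{x_j}\varrho\quad(2\le j\le n-1).$$
Then $(s,y_2,\dots,y_{n-1})$ are smooth coordinates for $\omega$ on the lower hemisphere. On $\overline B_2$ we have
$$|s|\le\pi/6,\qquad|Ds|=1/\varrho,\qquad Ds\cdot Dy_2=0,\qquad\langle D^2s\,Ds,Ds\rangle=0. \tag{5.1}$$

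Let $K$ be a large integer, $h=K^{-6}$ and $\delta=K^{-8}$. Let $\mathcal N$ be the set of directions whose coordinates lie in $[-1,1]$ and have the form
$$s=ih,\qquad y_2=jh+ih/K\quad(i,j\in\mathbb Z),\qquad y_3,\dots,y_{n-1}\in h\mathbb Z.$$
Let $d(x)$ be the angular distance from $\omega$ to $\mathcal N$. On $\overline B_1$ we have $d\le\ell:=C_0h$. The source will live on the thin tubes $\{d\le2\delta\}$.

**The subsolution, with gradient along the tubes.** Fix a smooth nondecreasing $\beta$ with $\beta(t)=t$ near $0$ and $\beta=1$ on $[1,\infty)$. Define $\Theta$ on $[0,2\ell]$ by
$$\Theta(0)=1,\qquad\Theta'(\theta)=(10\ell)^{1/3}\beta(\theta/\delta)(3-\theta/\ell).$$
If $\theta$ is the angle between $\omega$ and a fixed direction, then $r^2\Theta(\theta)$ is $C^2$, and
$$\Delta_\infty^N(r^2\Theta)=\frac{8\Theta^3+6\Theta\Theta'^2+\Theta'^2\Theta''}{4\Theta^2+\Theta'^2}.$$
For large $K$ we have $8\Theta^3+6\Theta\Theta'^2\le9$. Moreover $\Theta'^2\Theta''\le-10$ for $\theta\ge\delta$, and $\Theta'^2\Theta''\le C\ell/\delta\le CK^2$ for $\theta\le\delta$.

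Since $\Theta$ is increasing,
$$U_0=2+\tfrac1{100}-\tfrac18r^2\Theta(d)$$
is locally a finite maximum of $C^2$ functions whose gradients are comparable to $1$. Each satisfies $F\le A K^2\mathbf 1_{\{d\le\delta\}}$ where it realizes the maximum, for a fixed constant $A$.

Choose a smooth $f$ with $0\le f\le AK^2$, supported in $B_1\cap\{d\le2\delta\}$, such that
$$f=AK^2\ \text{ on }\overline B_{1/2}\cap\{d\le\delta\},\qquad \|f\|_{C^m}\le C_mK^{2+8m}.$$

We have $U_0\le x_n+\frac1{100}-\frac18|x|^2$, so $U_0<x_n$ for $|x|\ge\frac13$. Also $U_0(0)\to\frac1{100}$ as $K\to\infty$. Let $\eta=10^{-3}$. Take $a$ so large that $|x|+x_n\le\eta$ on $\overline B(-ae_n,10)$, and let $R=4(a+10)$. Put
$$U=\max\big\{x_n,\ U_0,\ 4\eta-(1+4\eta/R)|x|\big\},$$
where $U_0$ is counted only in $B_1$. The last entry is $\infty$-harmonic off $0$ and lies below $U_0$ near $0$. Hence property 1 of Proposition 4.1 holds.

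**The supersolution, with gradient across the tubes.** On $\operatorname{supp}f$, the coordinates $(s,y_2)$ are within $A'\delta$ of those of a point of $\mathcal N$, for a fixed $A'$. Choose $\psi\in C_c^\infty(-Kh/2,Kh/2)$ with
$$|\psi|\le(Kh)^2,\qquad|\psi'|\le Kh,\qquad\psi''\le\tfrac14,\qquad \psi''\le-cK^3\ \text{ on }[-A'\delta,A'\delta].$$
Such a $\psi$ exists because $K^3\delta=Kh$: prescribe an even $\psi''$ with integral zero.

Let $\xi\in C_c^\infty(-\frac12,\frac12)$ satisfy $0\le\xi\le1$ and $\xi=1$ on $[-\frac14,\frac14]$. Writing $y=y_2$, define
$$V=s-\tfrac14s^2+\sum_{i,j\in\mathbb Z}\psi(s-ih)\,\xi(Ky/h-Kj-i).$$
The summands have disjoint supports, because $Kj+i=Kj'+i'$ forces $i-i'\in K\mathbb Z$. Hence, on $\overline B_2$,
$$\tfrac12\le V_s\le\tfrac32,\quad V_{ss}\le-\tfrac14,\quad|V_y|\le CK^{-3},\quad|V_{sy}|\le CK^2,\quad|V_{yy}|\le CK^4.$$
In addition, $V_{ss}\le-cK^3$ on $\operatorname{supp}f$. By (5.1),
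$$\langle D^2V\,DV,DV\rangle=\varrho^{-4}V_s^2V_{ss}+O\big(|V_yV_{sy}|+V_y^2|V_{yy}|+|V_y|\big)=\varrho^{-4}V_s^2V_{ss}+O(K^{-1}).$$
Since $|DV|$ is comparable to $1$, we obtain $F[V]\ge c|V_{ss}|\ge c'(1+Kf)$. This proves Proposition 4.1 in case (a), with $M$ comparable to $K$. ∎

## 6. A snowflake

In this section $d\ge3$ is the dimension, $1<p<\infty$, $p\ne2$, and $\varsigma=\operatorname{sign}(p-2)$. Surface integrals are taken with respect to $\mathcal H^{d-1}$. We write $\omega_{d-1}$ for the volume of the unit ball of $\mathbb R^{d-1}$.

**Lemma 6.1.** *There is $c_0>0$ such that, for all small $\varepsilon>0$, there are $g\in C^\infty(\mathbb R)$ and $\Psi\in C_c^\infty(B_1)$ with the following properties.*

- *$g(0)=0$, $\varsigma g''\ge0$, $g''$ has compact support, and $g'=1$ on $[2,\infty)$.*
- *$|g'-1|\le C\varepsilon^4$ and $\|\Psi\|_{C^1}\le C\varepsilon$.*
- *$Z=g(x_d)+\Psi$ satisfies $\varsigma\Delta_p^NZ>0$ on $\overline B_1\cap\{Z\ge0\}$.*
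- *On $\Gamma=B_1\cap\{Z=0\}$,*
$$\int_\Gamma|DZ|=\omega_{d-1}+\varsigma c_0\varepsilon^3+O(\varepsilon^4),\qquad\int_\Gamma|DZ|^{p-1}=\omega_{d-1}+O(\varepsilon^4).$$

*Proof.* **A periodic approximate solution.** Write $x=(y,t)\in\mathbb R^{d-1}\times\mathbb R$. Take unit vectors $k_1,k_2,k_3\in\mathbb R^{d-1}$ with sum zero, and put $\psi_0=\sum_j\cos(k_j\cdot y)$. Brackets $\langle\cdot\rangle$ denote the mean in $y$. Since $\Delta\psi_0=-\psi_0$, two integrations by parts give
$$\big\langle D^2\psi_0(\nabla\psi_0,\nabla\psi_0)\big\rangle=\tfrac12\big\langle\psi_0|\nabla\psi_0|^2\big\rangle=\tfrac14\langle\psi_0^3\rangle=\tfrac38. \tag{6.1}$$

Let $\psi_1=e^{-t/\sqrt{p-1}}\psi_0$ and $Z^a=t+a\psi_1+a^2\psi_2+a^3\psi_3$. The coefficient of $a^j$ in $\Delta_p^NZ^a$ is $((p-1)\partial_t^2+\Delta_y)\psi_j$, plus a polynomial without constant term in the derivatives of $\psi_1,\dots,\psi_{j-1}$.

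This linear operator maps the span of the functions $t^le^{-\mu t}e^{ik\cdot y}$, with $\mu>0$ and $k\in\mathbb Zk_1+\mathbb Zk_2$, onto itself. So we can choose real $\psi_2,\psi_3$ in that span such that, for small $a$,
$$|\Delta_p^NZ^a|\le Ca^4e^{-ct}\qquad(t\ge-1).$$

Let $I(s)$ and $J(s)$ be the integrals of $|DZ^a|$ and $|DZ^a|^{p-1}$ over $\{Z^a=s\}$, per unit horizontal area. Both tend to $1$ as $s\to\infty$. The divergence theorem gives $J(0)=1+O(a^4)$.

By the divergence theorem and the coarea formula, $I'(s)$ is the corresponding integral of $\Delta Z^a/|DZ^a|$. With $\mathcal K=\operatorname{div}(DZ^a/|DZ^a|)$, we have
$$(p-1)\Delta Z^a=\Delta_p^NZ^a+(p-2)|DZ^a|\mathcal K.$$
The level set is a graph $t=X(y)$, where $X=s-a\psi_1(y,s)+O(a^2e^{-cs})$ in $C^2$. On it, $\mathcal K=-\operatorname{div}(\nabla X/\sqrt{1+|\nabla X|^2})$. Integrating by parts and using (6.1), we get
$$\Big\langle\mathcal K\sqrt{1+|\nabla X|^2}\Big\rangle=\Big\langle\frac{D^2X(\nabla X,\nabla X)}{1+|\nabla X|^2}\Big\rangle=-\tfrac38a^3e^{-3s/\sqrt{p-1}}+O(a^4e^{-cs}).$$
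Integration in $s$ now yields
$$I(0)=1+\frac{p-2}{8\sqrt{p-1}}\,a^3+O(a^4). \tag{6.2}$$

**Localization.** Let $L=\varepsilon^{-4}$. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi(0)=1$. Fix a smooth $\theta(t)$ that vanishes for $t\le-1$ and equals $1$ for $t\ge-\frac12$. Put
$$\Psi_*=\theta(t)\sum_{j=1}^3\big(\varepsilon\chi(x/L)\big)^j\psi_j.$$
For $t\ge-\frac12$ we have $|D^2\Psi_*|\le C\varepsilon e^{-ct}$ and $|\Delta_p^N(t+\Psi_*)|\le C\varepsilon^4e^{-ct}$.

Choose $g_*$ with $g_*(0)=0$, $g_*'(2L)=1$ and $\operatorname{supp}g_*''\subset[-2,2L]$. Require $0\le\varsigma g_*''\le A\varepsilon^4e^{-ct}$, with equality on the right on $[-1,L]$. For $-\frac12\le t\le L$,
$$\varsigma\Delta_p^N(g_*+\Psi_*)\ge\big(\min\{1,p-1\}A-C-CA\varepsilon\big)\varepsilon^4e^{-ct}.$$
This is positive for a fixed large $A$ and all small $\varepsilon$. Also $g_*+\Psi_*<0$ for $t\le-\frac12$.

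Set $g(t)=g_*(Lt)/L$ and $\Psi(x)=\Psi_*(Lx)/L$. Over each period cell, the zero set of $g_*+\Psi_*$ and the gradient on it differ by $O(\varepsilon^4)$ from those of $Z^a$, with $a=\varepsilon\chi$ frozen. Cells that meet $\partial B_L$ make up a fraction $O(1/L)$ of the total. Summing over cells and using (6.2) gives both integrals, with
$$c_0=\frac{|p-2|}{8\sqrt{p-1}}\int\chi(y,0)^3dy.\qquad∎$$

**Proposition 6.2.** *Let $\mathcal D\subset\mathbb R^d$ be a ball, and let $\mathcal L=\Delta_p^N+\mathbf b\cdot D$ with $\mathbf b$ bounded. Let $h_0\in C^\infty(\overline{\mathcal D})$ be positive on $\partial\mathcal D$ and have a nonempty zero set. Assume that $Dh_0\ne0$ and $\varsigma\mathcal Lh_0\ge0$ on $\{h_0\ge0\}$.*

*Given $\varepsilon_0>0$, there are $\lambda\in(0,1)$, $\sigma<d$, smooth functions $T_N\ge0$, and probability densities $f_N\in C_c^\infty(\mathcal D)$, for $N\ge1$, with the following properties. The constants do not depend on $N$.*

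1. *$|T_N-h_0^+|\le\varepsilon_0$, and $\operatorname{supp}f_N$ lies within $\varepsilon_0$ of $\{h_0=0\}$.*
2. *$DT_N\ne0$ where $T_N>0$, and $D^2T_N=0$ where $T_N=0$.*
3. *$\|f_N\|_{C^m}\le C_m^N$, and $\int_Bf_N\le Cr^\sigma$ for every ball $B$ of radius $r$.*
4. *If $p>2$, then $\sigma>d-1$, $\operatorname{supp}f_N\subset\{T_N>0\}$, and $\mathcal LT_N\ge c\lambda^{-N}f_N$ on $\{T_N>0\}$.*
5. *If $p<2$, then $\sigma>d-p$, and $\mathcal LT_N\le C\lambda^Nf_N$ on $\{T_N>0\}$.*

*Proof.* By homogeneity we may assume $|Dh_0|<1$. We choose small numbers $\varepsilon,\vartheta,\tau,t_0$, in that order. Take $g,\Psi$ from Lemma 6.1, and put $t_k=\tau^kt_0$.

**Step 1: iteration.** We construct smooth functions $h_k$, and write
$$\Sigma_k=\{h_k=0\},\qquad w_k=|Dh_k|,\qquad\delta_k=t_k/w_k.$$
The inductive hypotheses are that $w_k>0$ and $\varsigma\mathcal Lh_k\ge0$ on $\{h_k\ge0\}$, and that for every $x\in\Sigma_k$,
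$$|D^2h_k|\le\vartheta\,w_k(x)/\delta_k(x)\quad\text{on }B(x,1000\,\delta_k(x))\subset\mathcal D. \tag{6.3}$$
They hold for $k=0$ if $t_0$ is small. Condition (6.3) implies slow variation:

> (S) If $x,x'\in\Sigma_k$ and $|x-x'|<1000\max\{\delta_k(x),\delta_k(x')\}$, then $|Dh_k(x)-Dh_k(x')|\le C\vartheta w_k(x)$.

Choose a maximal family of balls $B_i=B(x_i,\delta_k(x_i))$, with $x_i\in\Sigma_k$, whose closures are disjoint. By (S), there is a Borel partition $\{P_i\}$ of $\Sigma_k$ with $\Sigma_k\cap B_i\subset P_i\subset3B_i$. Let $O_i$ be a rotation taking $e_d$ to $Dh_k(x_i)/w_k(x_i)$. Define
$$h_{k+1}=t_k\,g(h_k/t_k)+t_k\sum_i\Psi\big(O_i^{-1}(x-x_i)/\delta_k(x_i)\big).$$

Outside the balls we have $\Sigma_{k+1}=\Sigma_k$, and (2.1) shows that the sign condition persists. In $B_i$, the rescaled $h_{k+1}$ tends to $Z$ in $C^2$ as $\vartheta\to0$, and the rescaled drift is $O(\delta_k(x_i))$. This is $O(t_0)$ by (6.5) below. So the sign condition holds in $B_i$ by Lemma 6.1.

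Write $w=w_k(x_i)$ and $\delta=\delta_k(x_i)$. By (6.3) and (S),
$$|Dh_{k+1}-Dh_k(x_i)|\le C\varepsilon w,\qquad|D^2h_{k+1}|\le C_\varepsilon w/\delta\qquad\text{on }500B_i. \tag{6.4}$$
The sets $Q_i=(P_i\setminus B_i)\cup(\Sigma_{k+1}\cap B_i)$ partition $\Sigma_{k+1}$. For $x\in P_i$ and $x'\in Q_i$,
$$|x-x'|\le7\delta_k(x),\qquad\tfrac12\le w_{k+1}(x')/w_k(x)\le2.$$
In particular $\delta_{k+1}(x')\le2\tau\delta$. So (6.4) gives (6.3) for $k+1$ if $\tau$ is small. Inductively, on $\Sigma_k$,
$$ct_0(\tau/2)^k\le\delta_k\le Ct_0(2\tau)^k. \tag{6.5}$$
All the $\Sigma_k$ therefore lie within $O(t_0)$ of $\Sigma_0$. Also $|h_{k+1}^+-h_k^+|\le Ct_k$.

**Step 2: gain on each cell.** The set $P_i$ has area comparable to $\delta^{d-1}$. On $P_i\setminus B_i$ we have $w_{k+1}=g'(0)w_k$. So for small $\vartheta$, Lemma 6.1 gives
$$\begin{aligned}\int_{Q_i}w_{k+1}-\int_{P_i}w_k&=w\,\delta^{d-1}\big(\varsigma c_0\varepsilon^3+O(\varepsilon^4)\big),\\ \int_{Q_i}w_{k+1}^{p-1}-\int_{P_i}w_k^{p-1}&=w^{p-1}\delta^{d-1}O(\varepsilon^4).\end{aligned} \tag{6.6}$$

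Put $\Phi(t)=(t-t^{p-1})^+$ if $p>2$, and $\Phi(t)=t$ if $p<2$. We claim that, for some $\lambda\in(\frac12,1)$ independent of $\tau$,
$$\int_{P_i}\Phi(w_k)\le\lambda\int_{Q_i}\Phi(w_{k+1})\quad(p>2),\qquad\int_{Q_i}\Phi(w_{k+1})\le\lambda\int_{P_i}\Phi(w_k)\quad(p<2). \tag{6.7}$$
For $p<2$ this is immediate from (6.6).

For $p>2$ we may assume that $w_k<1$ somewhere on $P_i$. Then $w\le2$, and $\Phi(w_k)\le w_k-w_k^{p-1}+C\vartheta w$ on $P_i$. Subtracting the two identities in (6.6) gives
$$\int_{Q_i}\Phi(w_{k+1})\ge\int_{P_i}\Phi(w_k)+\tfrac12c_0\varepsilon^3w\delta^{d-1}.$$
Since $\int_{P_i}\Phi(w_k)\le Cw\delta^{d-1}$, this proves (6.7).

**Step 3: the density.** Define random points $\xi_k\in\Sigma_k$ as follows. The density of $\xi_0$ is proportional to $\Phi(w_0)$. Given $\xi_k\in P_i$, the point $\xi_{k+1}$ has density proportional to $\Phi(w_{k+1})$ on $Q_i$. By (6.7), cells for which this is undefined have probability zero.

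Let $\theta_k$ be the surface density of $\xi_k$. Induction with (6.6) and (6.7) gives
$$\begin{aligned}&\theta_k\le C\lambda^k\Phi(w_k)\le C\lambda^k\min\{1,w_k\}&&(p>2),\\ &c\lambda^{-k}w_k\le\theta_k\le C2^kw_k\le C4^k&&(p<2).\end{aligned} \tag{6.8}$$

If $p>2$, define $\beta\in(0,1)$ by $(\tau/2)^\beta=\lambda$, and put $\sigma=d-1+\beta$. If $p<2$, put $\beta=(p-1)/2$ and $\sigma=d-1-\beta$, and require $(2\tau)^\beta\le\frac14$. In both cases, (6.5) and (6.8) give
$$\sup\theta_k\le Cr^{\sigma-d+1}\qquad\text{whenever }\inf_{\Sigma_k}\delta_k\le r\le\sup_{\Sigma_{k-1}}\delta_{k-1}. \tag{6.9}$$

Fix $N$, and write $\nu=Dh_N/w_N$. Let $Y$ be an independent random vector with a fixed density in $C_c^\infty(B_1)$ that is positive on $\overline B_{1/2}$. Define $f_N$ to be the density of
$$\xi_*=\xi_N+\delta_N(\xi_N)\big(2\nu(\xi_N)+Y\big).$$
By (6.5), $\|f_N\|_{C^m}\le C_m^N$. For $x\in\Sigma_N$ and $\delta=\delta_N(x)$, property (S) gives
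$$\begin{aligned}f_N(z)&\le C\delta^{-1}\sup_{\Sigma_N\cap B(x,10\delta)}\theta_N&&\text{if }|z-x|\le5\delta,\\ f_N(z)&\ge c\,\delta^{-1}\inf_{\Sigma_N\cap B(x,\delta)}\theta_N&&\text{if }|z-x-2\delta\nu(x)|\le\delta/4.\end{aligned} \tag{6.10}$$

**Step 4: the growth bound.** Every path of the process satisfies $|\xi_*-\xi_k|\le8\delta_k(\xi_k)$. Let $B$ be a ball of radius $r$. We may assume that $r<\inf_{\Sigma_0}\delta_0$, and that some path $(z_k)$ has its endpoint in $B$.

Suppose first that $r<\delta_N(z_N)$. Then (6.9) and (6.10) give
$$\int_Bf_N\le Cr^d\delta_N(z_N)^{\sigma-d}\le Cr^\sigma.$$

Otherwise choose $1\le k\le N$ with $\delta_k(z_k)\le r<\delta_{k-1}(z_{k-1})$. Any other path $(z_k')$ ending in $B$ satisfies
$$|z_k-z_k'|\le10r+8\delta_k(z_k').$$
By (S) this forces $\delta_k(z_k')\le2r$, so $z_k'\in\overline B(z_k,26r)$. By (6.4), the part of $\Sigma_k$ in this ball lies in a $1$-Lipschitz graph. Hence, by (6.9),
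$$\int_Bf_N\le Cr^{d-1}\sup\theta_k\le Cr^\sigma.$$
This proves property 3.

**Step 5: the function $T_N$.** Fix a smooth convex $G$ with $G=0$ on $(-\infty,0]$ and $G'=1$ on $[5,\infty)$. If $p>2$, require $G''>0$ on $[\frac12,4]$. If $p<2$, require $\operatorname{supp}G''\subset[1.9,2.1]$.

Put $T_N=t_NG(h_N/t_N)$. Properties 1 and 2 hold for small $t_0$. On $\{T_N>0\}$,
$$\mathcal LT_N=G'\,\mathcal Lh_N+(p-1)G''\,w_N/\delta_N. \tag{6.11}$$

If $p>2$, then $h_N/t_N\in[\frac12,4]$ on $\operatorname{supp}f_N$. On that set (6.8) and (6.10) give $f_N\le C\lambda^Nw_N/\delta_N$. With (6.11), this proves property 4.

If $p<2$, let $z$ satisfy $h_N(z)/t_N\in[1.9,2.1]$. Follow the gradient line of $h_N$ down from $z$ to a point $x\in\Sigma_N$. By (6.3), $z$ lies within $\delta_N(x)/4$ of $x+2\delta_N(x)\nu(x)$. So (6.8) and (6.10) give $f_N\ge c\lambda^{-N}w_N/\delta_N$ at $z$. With (6.11), this proves property 5. ∎

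## 7. The blocks for finite $p$

Here $\gamma=0$, $a=0$ and $R=20$. In both cases $M$ will be comparable to $\lambda^{-N}$. Property 3 of Proposition 4.1 then follows from $\|f_N\|_{C^m}\le C_m^N$.

### Case (b): $2<p<\infty$, $n\ge3$

Apply Proposition 6.2 with $d=n$, $\mathcal D=B_2$, $\mathbf b=0$, $h_0=|x|^2-\frac14$ and $\varepsilon_0=\frac14$. Let $f=f_N$.

**The supersolution.** Put
$$V=\min\big\{1-e^{T_N},\ -\mu(1+|x|^2)\big\},$$
with $\mu>0$ so small that the first entry is strictly smaller on $\operatorname{supp}f$. Where the first entry is active we have $T_N>0$, and
$$F[1-e^{T_N}]\ge c\lambda^{-N}f+(p-1)|DT_N|^2.$$
The second entry satisfies $F=2\mu(n+p-2)>0$. So $V$ is bounded uniformly in $N$, and $F[V]\ge c\lambda^{-N}f+c_N$ with $c_N>0$.

**The subsolution.** We have $\int_Bf\le Cr^{n-1+\beta}$ for balls of radius $r$, with $0<\beta<1$. Hence the gradient of the Newtonian potential of $f$ is bounded in $C^\beta(\overline B_{20})$. So $f$ is bounded, uniformly in $N$, in the space
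$$\mathcal Y=\{\operatorname{div}\mathbf G:\mathbf G\in C^\beta(\overline B_{20})\}$$
with its quotient norm.

Let $\mathcal X$ be the space of $C^{1,\beta}(\overline B_{20})$ functions with zero boundary values. The map $w\mapsto-\Delta_p(x_n+w)$ is $C^1$ from a neighborhood of $0$ in $\mathcal X$ to $\mathcal Y$. Its derivative at $0$ is $-\Delta-(p-2)\partial_n^2$, which is an isomorphism [GT, Theorem 8.34].

By the inverse function theorem, for small $\mu'>0$ there is $U$ with $-\Delta_pU=\mu'f$ in $B_{20}$ and $U=x_n$ on $\partial B_{20}$. Moreover,
$$U=x_n+\mu'\chi+o(\mu')\quad\text{in }C^{1,\beta},\text{ uniformly in }N,$$
where $\chi$ is the Green potential of $f$ for the linearized operator.

Since $f$ is a probability density on $B_1$, we have $\chi\ge c>0$ on $\overline B_{10}$. Fix $\mu'$ small. Then $U\ge x_n+c\mu'/2$ on $\overline B_{10}$, and $|DU|\ge\frac12$ everywhere. So $U$ is smooth in $B_{20}$, and
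$$F[U]=\mu'|DU|^{2-p}f\le f.$$
This proves Proposition 4.1 in case (b).

### Case (c): $1<p<2$, $n\ge4$

Let $\varrho$ and $s$ be as in §5. Now put $d=n-1$ and
$$y=(\varrho-4,x_2,\dots,x_{n-1})\in\mathbb R^d.$$
Thus $|y|$ is the distance to the circle of radius $4$ about $4e_n$ in the $(x_1,x_n)$-plane. On that circle $|x|^2=8x_n$. On functions of $y$, the operator $\Delta_p^N$ of $\mathbb R^n$ acts as $\mathcal L=\Delta_{p,y}^N+\varrho^{-1}\partial_{y_1}$.

Let $r_0=\varepsilon_0=10^{-3}$, $\mathcal D=\{|y|<2r_0\}$ and $h_0=A(e^{-qr_0^2}-e^{-q|y|^2})$. Choose $q$ so large that $\mathcal Lh_0\le0$ for $r_0\le|y|\le2r_0$. Choose $A$ so that $h_0=2$ on $\partial\mathcal D$. Then apply Proposition 6.2.

**The subsolution.** Define
$$U_0=\max\big\{x_n,\ \tfrac1{100}-T_N(y)\big\}\quad\text{for }|y|<2r_0,\qquad U_0=x_n\quad\text{elsewhere}.$$
The second entry is inactive near $\{|y|=2r_0\}$. It can be active only where $x_n\le\frac1{100}$, hence only in $B_{1/2}$.

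Let $\chi\in C_c^\infty(B_1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. By properties 2 and 5,
$$F[U_0]\le f:=C\lambda^N\chi(x)f_N(y).$$
Also $U_0\ge x_n+\frac1{200}$ on $B_{r_0}$.

Take $q'$ large and then $\mu$ small, independently of $N$. Then
$$U_1=x_n+\mu\big(e^{-q'|x|^2}-e^{-400q'}\big)$$
satisfies $F[U_1]\le0$ for $r_0/2\le|x|\le20$, and $U_1<U_0$ on $B_{r_0}$. So $U=\max\{U_0,U_1\}$ has property 1 of Proposition 4.1.

**The supersolution.** Let $\tilde V\in W_0^{1,p}(\{|y|<3\})$ minimize
$$\int\Big(\tfrac1p\big(\varrho^{-2}+|D\tilde V|^2\big)^{p/2}-f_N\tilde V\Big)\varrho\,dy.$$
The minimizer is nonnegative. It is smooth in the interior, because the integrand is smooth and nondegenerate. We show that it is bounded uniformly in $N$.

The measure $\nu=(1+f_N)\,dy$ on $\{|y|<3\}$ gives mass at most $Cr^\sigma$ to balls of radius $r$. Adams's trace inequality [M, §1.4] therefore gives
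$$\|\psi\|_{L^\ell(\nu)}\le C\|D\psi\|_{L^p}\quad\text{for }\psi\in W_0^{1,p},\qquad \ell=\frac{p\sigma}{d-p}>p.$$
Test the Euler–Lagrange equation with $\psi=(\tilde V-t)^+$, and put $E_t=\{\tilde V>t\}$. We obtain
$$\|D\psi\|_p^p\le C\nu(E_t)+C\|D\psi\|_p\,\nu(E_t)^{1-1/\ell}.$$
Since the total mass of $\nu$ is fixed, this yields $\|D\psi\|_p\le C\nu(E_t)^{1/p}$. Hence
$$\nu(E_{t'})\le C(t'-t)^{-\ell}\nu(E_t)^{\ell/p}\qquad(t'>t\ge0).$$
Stampacchia's iteration gives $\tilde V\le C$.

On $\overline B_2$ put $V_0=s+\tilde V(y)$. Then
$$|DV_0|^2=\varrho^{-2}+|D\tilde V|^2\ge\tfrac1{36},\qquad-\Delta_pV_0=f_N(y).$$
Since $p<2$, we have $F[V_0]=|DV_0|^{2-p}f_N\ge f_N/6$. By (2.1), the uniformly bounded function $V=-e^{-V_0}$ satisfies $F[V]\ge c(1+\lambda^{-N}f)$.

This proves Proposition 4.1 in case (c), and completes the proof of Theorem 1. ∎
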